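\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Prb}{\mathbf{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Gap}{\operatorname{Gap}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ind}[1]{\mathbb{I}[#1]}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\PSW}{P_{\mathrm{SW}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\renewcommand{\epsilon}{\varepsilon}

\title[The relaxation time of Swendsen-Wang dynamics]{Swendsen-Wang dynamics for the ferromagnetic Ising model has relaxation time $\widetilde O(n^{1/3})$ on every graph}
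\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We analyse Swendsen-Wang dynamics for the ferromagnetic Ising model on an arbitrary $n$-vertex graph, with arbitrary interactions and consistent (possibly trivial) external fields. Peres conjectured that it mixes in $O(n^{1/4})$ steps. By perturbing its percolation step one cluster at a time, we prove:
\begin{enumerate}
\item the relaxation time is $O(n^{1/3}\log^2 n)$, with an absolute constant;
\item from a warm start, the chain mixes in $O(\cV^{1/4}\log^{3/2}n)$ steps, where $\cV$ is $n$ plus the variance of the energy.
\end{enumerate}
The second bound attains the conjectured exponent $1/4$, for warm starts, whenever the specific heat is at most polylogarithmic. On every graph this is the case at all but a small set of temperatures.
\end{abstract}

\maketitle

\section{Introduction}

The Ising model is the basic mathematical model of a ferromagnet and a standard test case for Markov chain Monte Carlo methods. Let $G=(V,E)$ be a graph with $n\ge2$ vertices and $m$ edges. Each edge has an interaction $\beta_e>1$ and each vertex has an external field $\lambda_v\in(0,1]$. The \emph{Gibbs distribution} $\pi$ over $\{0,1\}^V$ is
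\[
\pi(\sigma)\propto\wt(\sigma):=\prod_{e=\{u,v\}\in E}\beta_e^{\ind{\sigma_u=\sigma_v}}\prod_{v\in V}\lambda_v^{\sigma_v}.
\]
We call this a \emph{ferromagnetic Ising model with consistent fields}. The model without fields is the case $\lambda_v=1$ for all $v$.

The dynamics of Swendsen and Wang \cite{SW87}, denoted $\PSW$, samples from $\pi$ by percolating on the monochromatic edges and then recolouring the resulting clusters. It was designed to reduce the slowdown of local chains at a phase transition, and in simulations it does so remarkably well. Long, Nachmias, Ning, and Peres \cite{LNNP14} proved that its mixing time on the complete graph at criticality is $\Theta(n^{1/4})$. Peres conjectured that no graph and no temperature is worse (see \cite{FGW23,CJMYZ26}).

The bounds in the literature for general graphs are far larger. They rely on the even subgraph representation behind the algorithm of Jerrum and Sinclair \cite{JS93}. Guo and Jerrum \cite{GJ18} used it to show that the edge-flipping dynamics of the random cluster model has relaxation time $O(n^4m^2)$. By Ullrich's comparison \cite{Ull14}, so does $\PSW$. Feng, Guo, and Wang \cite{FGW23} extended this to consistent fields, and pointed out that spectral independence seems unable to explain the exponent $1/4$. For uniform interactions without fields, a recent result of Feng, Guo, and Zhang \cite{FGZ26} improves the relaxation time to $O(nm)$. All these arguments pass through a chain that updates one edge per step, so they cannot give a bound below $m$.

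Recall that the \emph{spectral gap} $\Gap(P)$ of a reversible chain $P$ is one minus its second largest eigenvalue. The \emph{relaxation time} is $1/\Gap(P)$. It governs the exponential decay of autocorrelations, and its growth at a phase transition defines the dynamic critical exponent. Our first result bounds it within a factor $n^{1/12}\log^2n$ of the conjectured value.

\begin{theorem}\label{thm:gap}
There is an absolute constant $c>0$ such that, for any ferromagnetic Ising model with consistent fields on $n\ge2$ vertices,
\[
\Gap(\PSW)\ge\frac{c}{n^{1/3}\log^2n}.
\]
\end{theorem}

The bound does not depend on the number of edges, the degrees, the interactions or the fields.

The proof works with $\PSW$ directly. The Dirichlet form of a function $f(\sigma)$ is $\Ex(f-g)^2$, where $g$ is the conditional expectation of $f$ given the clusters. Any random variable $I$ with $\Ex[I\mid\sigma]=0$ therefore yields a lower bound on it, through
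\begin{equation}\label{eq:duality}
\Ex[gI]=\Ex[(g-f)I]\le\sqrt{\Ex(f-g)^2\cdot\Ex I^2}.
\end{equation}
We take $I$ to be the derivative of the log-likelihood of the percolation step under an adaptive change of its edge probabilities. The task is to find a small change that moves $g$.

The main new ingredient is a reflection identity (Sections~\ref{sec:explore} and~\ref{sec:realise}). Explore one cluster while reducing the bond rates by adaptively chosen factors $1-a$. Given the outcome, the spins outside the cluster form an Ising model with some field $\nu$. The factors $1+a$ would give the field $-\nu$. These two models have the same partition function. Hence the two log-likelihoods differ only by a term linear in $a$ and a term of order $a^3$ with a definite sign. This bounds the sum of $a^3$ over the bonds, independently of the graph. The exploration finds fewer than $n$ bonds, so H\"older's inequality bounds $\Ex I^2$, which is the expected sum of $a^2$, by $O(n^{1/3})$.

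The reflection controls a finite perturbation, whereas \eqref{eq:duality} needs a derivative. We use the Griffiths--Hurst--Sherman (GHS) inequality to show that the derivative retains a constant fraction of the effect, and then iterate. The iteration is the only source of logarithms.

The sum of $a$ itself can be bounded by the fluctuations of the energy. Define
\[
\cV:=n+\Var_\pi(\log\wt).
\]
The quantity $\Var_\pi(\log\wt)/n$ is the \emph{specific heat}. Interpolating between the first and third moments of $a$ gives the exponent $1/4$.

\begin{theorem}\label{thm:warm}
There is an absolute constant $C$ such that the following holds for any ferromagnetic Ising model with consistent fields on $n\ge2$ vertices. For any $f:\{0,1\}^V\to[0,1]$ and $0<\delta\le1/4$,
\[
\Var_\pi(\PSW^tf)\le\delta\qquad\text{whenever}\qquad t\ge C(\cV/\delta)^{1/4}\log^{3/2}(n/\delta).
\]
Consequently, if a distribution $\pi_0$ satisfies $\Var_\pi(\pi_0/\pi)\le\Gamma$, where $\Gamma\ge1$, then for $0<\epsilon\le1/2$,
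\[
d_{\mathrm{TV}}(\pi_0\PSW^t,\pi)\le\epsilon\qquad\text{whenever}\qquad t\ge C(\Gamma\cV/\epsilon^2)^{1/4}\log^{3/2}(n\Gamma/\epsilon^2).
\]
\end{theorem}

Li and Sokal \cite{LS89} showed that a large specific heat forces $\PSW$ to be slow. Theorem~\ref{thm:warm} is a partial converse. From a warm start, meaning $\Gamma=O(1)$, only a large specific heat can prevent mixing in $\widetilde O(n^{1/4})$ steps.

Several critical models have $\cV=\widetilde O(n)$. One is the complete graph, where the magnetisation is of order $n^{3/4}$ and $\cV=\Theta(n)$. Others are the two-dimensional torus \cite{FF69} and boxes of $\mathbb{Z}^d$ with free boundary for $d\ge4$, the latter by the Lebowitz inequality and the infrared bound (see \cite{Sok79}). Moreover, no graph has a large specific heat at many temperatures.

\begin{corollary}\label{cor:most}
Fix any ferromagnetic Ising model with consistent fields, and for $\alpha>0$ consider the model with parameters $\beta_e^\alpha$ and $\lambda_v^\alpha$. For any $L\ge1$ there is a set $\mathcal{B}\subseteq(0,\infty)$ with $\int_{\mathcal{B}}d\alpha/\alpha\le1/L$ such that, for every $\alpha\notin\mathcal{B}$, Swendsen-Wang dynamics comes within total variation distance $1/4$ of stationarity in $O((Ln)^{1/4}\log^{3/2}n)$ steps from any warm start.
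\end{corollary}

The usual comparison can now be run in the opposite direction, from $\PSW$ to the edge-flipping dynamics.

\begin{corollary}\label{cor:glauber}
For any ferromagnetic Ising model with consistent fields and $m\ge1$, Glauber dynamics for the associated weighted random cluster model has relaxation time $O(mn^{1/3}\log^2n)$.
\end{corollary}

Our argument borrows from several sources. For a constant perturbation, the variable $I$ of a single cluster is the fluctuation martingale of Aizenman, Kesten, and Newman \cite{AKN87}, which Hutchcroft \cite{Hut23} applied to graphical representations of the Ising model. Relative entropy along an exploration is used in percolation theory, for example in \cite{DM23}. Realising a change of measure by an adaptive change of rates is analogous to the F\"ollmer drift (see \cite{Leh13}). Covariance with one fixed increasing observable also serves as the measure of progress in \cite{FGZ26}. In Section~\ref{sec:gap} we reveal the bonds gradually, which is a localisation scheme in the sense of Chen and Eldan \cite{CE22}. Chen, Ju, Miao, Yin, and Zhang \cite{CJMYZ26} used this view of $\PSW$ to prove a constant spectral gap and $O(\log n)$ mixing, for fixed interactions, bounded degrees and fields bounded away from $1$.

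We do not settle Peres's conjecture, which concerns the worst initial state. For that mixing time, Theorem~\ref{thm:gap} gives only $O(n^{1/3}\log^2n\cdot\log(1/\pi_{\min}))$, where $\pi_{\min}$ is the smallest probability of a configuration. Replacing the last factor by a polylogarithm would follow from an analogue of the theorem for relative entropy. We also leave open whether $1/3$ can be replaced by $1/4$ in Theorem~\ref{thm:gap}.

\section{Preliminaries}

\subsection{Swendsen-Wang dynamics}\label{sec:SW}
One step of $\PSW$ from $\sigma\in\{0,1\}^V$ has two parts.
\begin{itemize}
\item Open each monochromatic edge $e$ independently with probability $1-1/\beta_e$. Let $\omega$ be the set of open edges. The connected components of $(V,\omega)$ are the \emph{clusters}.
\item Independently for each cluster $C$, give all of $C$ the spin $1$ with probability $\lambda_C/(1+\lambda_C)$, where $\lambda_C=\prod_{v\in C}\lambda_v$, and the spin $0$ otherwise.
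\end{itemize}
If $\sigma\sim\pi$, then the law of $\omega$ is the \emph{weighted random cluster model}, and the second part samples from the conditional law of $\sigma$ given $\omega$ \cite{ES88,FGW23}. Hence $\PSW$ is reversible and positive semidefinite. Its Dirichlet form is
\[
\cE_{\mathrm{SW}}(f):=\Ex_\pi[f\cdot(f-\PSW f)]=\Ex\Var(f(\sigma)\mid\omega).
\]
The spectral gap is the minimum of $\cE_{\mathrm{SW}}(f)/\Var_\pi(f)$ over non-constant $f$. Since all eigenvalues lie in $[0,1]$,
\begin{equation}\label{eq:one-step}
\Var_\pi(\PSW f)\le\Var_\pi(f)-\cE_{\mathrm{SW}}(f).
\end{equation}

\subsection{Removing the external fields}\label{sec:ghost}
A \emph{zero-field model} consists of a finite set $W$ and couplings $J_{uv}\ge0$ on the unordered pairs of $W$. Its distribution over $\{\pm1\}^W$ is
\[
\mu(\sigma)\propto\exp H(\sigma),\qquad H(\sigma):=\sum_{\{u,v\}\subseteq W}J_{uv}\sigma_u\sigma_v.
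\]
We view each pair $\{u,v\}$ as an interval of length $J_{uv}$. Given $\sigma\sim\mu$, each interval carries an independent Poisson process of \emph{bonds} with rate $1+\sigma_u\sigma_v$. A pair is open if it carries a bond. Thus bichromatic pairs are closed, and a monochromatic pair is open with probability $1-\exp(-2J_{uv})$. Let $\cC$ be the partition of $W$ into clusters. Given the open pairs, the clusters have independent uniform signs. Define
\[
\cE(f):=\Ex\Var(f(\sigma)\mid\cC)=\tfrac12\Ex\big(f(\sigma)-f(\sigma')\big)^2,
\]
where $\sigma$ and $\sigma'$ are conditionally independent copies given $\cC$.

Given a model with consistent fields, add a ghost vertex $o$ and let $W=V\cup\{o\}$. Put $J_e=\frac12\log\beta_e$ for $e\in E$, put $J_{vo}=\frac12\log(1/\lambda_v)$, and let all other couplings be zero. Write $\hat\sigma_v=\ind{\sigma_v\ne\sigma_o}$. Then $H(\sigma)-\log\wt(\hat\sigma)$ is constant, so $\hat\sigma\sim\pi$. Together with the open edges of $E$, it has the joint law of Section~\ref{sec:SW}. Conditioning also on the pairs containing $o$ can only decrease the expected conditional variance. Thus $\tilde f(\sigma):=f(\hat\sigma)$ satisfies
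\begin{equation}\label{eq:ghost}
\cE_{\mathrm{SW}}(f)\ge\cE(\tilde f),\qquad\Var_\pi(f)=\Var_\mu(\tilde f),\qquad\Var_\pi(\log\wt)=\Var_\mu(H).
\end{equation}
It therefore suffices to bound $\cE$ from below for zero-field models.

\subsection{Correlation inequalities}
For $U\subseteq W$ and $h\in\mathbb{R}^U$, let $\mu_{U,h}$ be the distribution over $\{\pm1\}^U$ proportional to $\exp H_{U,h}$, where
\[
H_{U,h}(\sigma):=\sum_{\{u,v\}\subseteq U}J_{uv}\sigma_u\sigma_v+h\cdot\sigma.
\]
We write $\avg{\cdot}_{U,h}$ and $\Cov_{U,h}$ for its expectation and covariance. A vector indexed by a superset of $U$ is restricted to $U$ when used as a field.

\begin{proposition}\label{prop:corr}
Let $h\ge0$, and write $\sigma_A=\prod_{u\in A}\sigma_u$.
\begin{itemize}
\item \textup{(Griffiths' inequalities \cite{Gri67,KS68})} For all $A,B\subseteq U$, $\avg{\sigma_A}_{U,h}\ge0$ and $\Cov_{U,h}(\sigma_A,\sigma_B)\ge0$.
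\item \textup{(GHS inequality \cite{GHS70})} For all $u,v,x\in U$, $\partial^2\avg{\sigma_v}_{U,h}/\partial h_u\partial h_x\le0$.
\end{itemize}
\end{proposition}

Thus, for $h,\nu\ge0$, the function $t\mapsto\avg{\sigma_v}_{U,h+t\nu}$ is non-decreasing and concave on $[0,\infty)$. This gives
\begin{equation}\label{eq:GHS}
0\le\avg{\sigma_v}_{U,h+\nu}-\avg{\sigma_v}_{U,h}\le\Cov_{U,h}(\nu\cdot\sigma,\sigma_v).
\end{equation}
Taking $h=0$ and integrating, we also obtain
\begin{equation}\label{eq:subgauss}
\log\avg{\exp(\nu\cdot\sigma)}_{U,0}=\int_0^1\avg{\nu\cdot\sigma}_{U,t\nu}\,dt\le\tfrac12\avg{(\nu\cdot\sigma)^2}_{U,0}.
\end{equation}

\subsection{Counting processes}
We consider counting processes $N$ with a bounded number of arrivals in a bounded time interval; see \cite{Bre81} for background. A process $y$ is \emph{predictable} if $y_s$ is a measurable function of $s$ and of the arrival times strictly before $s$. For bounded predictable $r\ge0$, the process $N$ has \emph{rate} $r$ if its arrival times $s_1<\dots<s_k$ have density
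\begin{equation}\label{eq:density}
\prod_{i=1}^kr_{s_i}\cdot\exp\Big(-\int r_s\,ds\Big).
\end{equation}
In that case, for bounded predictable $y$,
\[
M_s(y):=\int_{[0,s]}y_t\,(dN_t-r_t\,dt)
\]
is a right-continuous martingale. Writing $M(y)$ for its final value, we have
\begin{equation}\label{eq:isometry}
\Ex[M(y)M(y')]=\Ex\int y_sy'_sr_s\,ds=:(y,y').
\end{equation}
We put $\norm{y}_p^p:=\Ex\int|y_s|^pr_s\,ds=\Ex\int|y_s|^p\,dN_s$ and $\norm{y}:=\norm{y}_2$.

\section{The cluster exploration and its perturbations}\label{sec:explore}

We introduce a process that reveals the cluster of a single root, and compute how its law responds to a change of the bond rates.

\subsection{The exploration}
Fix a zero-field model on a set $W$ of at most $n$ vertices, and a root $\rho\in W$. In this section and the next, spins are measured relative to the root. Thus $\sigma\sim\mu_{U_0,h_0}$, where $U_0=W\setminus\{\rho\}$ and $h_0(u)=J_{\rho u}$.

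The exploration maintains a state $(U,h)$, starting from $(U_0,h_0)$. Fix an ordering of the vertices. While $h$ is not identically zero on $U$, do the following.
\begin{itemize}
\item Let $v$ be the first vertex of $U$ with $h(v)>0$. Decrease $h(v)$ at unit speed, while bonds arrive at rate $1+\sigma_v$.
\item If a bond arrives, remove $v$ from $U$ and add $J_{uv}$ to $h(u)$ for every remaining $u\in U$.
\end{itemize}
Let $(U_s,h_s)$ and $v_s$ be the state and the active vertex just before time $s$. Let $N$ count the bonds found; there are fewer than $n$ of them. The list of their arrival times is the \emph{history}, and it determines the whole evolution of the state. The exploration stops at a time $T\le\sum_{\{u,v\}}J_{uv}$, in a state $(U_*,0)$. Integrals without limits are over $[0,T]$.

In the language of Section~\ref{sec:ghost}, $h(v)$ is the total length not yet inspected of the intervals joining $v$ to $W\setminus U$. The exploration scans these intervals, and never scans any part twice. When it stops, all intervals between $W\setminus U_*$ and $U_*$ have been found empty. Hence $W\setminus U_*$ is the cluster of $\rho$, and no interval inside $U_*$ has been inspected. We write $X_u:=\ind{u\notin U_*}$ for $u\in U_0$.

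Let $\avg{\cdot}_s$ and $\Cov_s$ refer to $\mu_{U_s,h_s}$, extended by $\sigma_u=1$ for $u\notin U_s$. Define $\avg{\cdot}_*$ from $\mu_{U_*,0}$ in the same way. By spin-flip symmetry, $\avg{\sigma_u}_*=X_u$.

\subsection{Perturbing the rates}
For a bounded predictable process $a$, define
\begin{align*}
\nu^a_s(u)&:=\int_0^sa_t\ind{v_t=u}\,dt,&S^a&:=\sum_{u\in U_*}\nu^a_T(u)\sigma_u,\\
I^a&:=\int a_s\big(dN_s-(1+\sigma_{v_s})\,ds\big),&Y^a&:=\int a_s\big(dN_s-(1+X_{v_s})\,ds\big).
\end{align*}
Since $\sigma_u=1$ outside $U_*$,
\begin{equation}\label{eq:IYS}
I^a=Y^a-S^a.
\end{equation}
The variable $Y^a$ depends only on the history, and $S^a$ is symmetric under $\avg{\cdot}_*$.

When $\sup|a|<1$, let $\Prb_a$ be the law under which $\sigma\sim\mu_{U_0,h_0}$ and, given $\sigma$, bonds arrive at rate $(1+a_s)(1+\sigma_{v_s})$. The law of $\sigma$ is the same under every $\Prb_a$. We write $\Prb$ and $\Ex$ for the unperturbed case $a=0$, in which $\Ex[I^a\mid\sigma]=0$ for every bounded predictable $a$.

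\begin{lemma}\label{lem:posterior}
Let $a$ be predictable with $\sup|a|<1$.
\begin{enumerate}
\item Under $\Prb_a$, given the history before time $s$, the spins outside $U_s$ equal $1$ and the spins in $U_s$ have law $\mu_{U_s,h_s-\nu^a_s}$. Given the whole history, the spins in $U_*$ have law $\mu_{U_*,-\nu_T^a}$.
\item Under $\Prb_a$, the history alone has rate $(1+a_s)\big(1+\avg{\sigma_{v_s}}_{U_s,h_s-\nu^a_s}\big)$.
\item The density $Z^a$ of the law of the history under $\Prb_a$ with respect to its law under $\Prb$ satisfies
\begin{equation}\label{eq:likelihood}
\log Z^a=Y^a+\int\big(\log(1+a_s)-a_s\big)\,dN_s+\log\avg{\exp S^a}_*.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:density}, the joint density of $\sigma$ and the arrivals before $s$ is
\begin{equation}\label{eq:joint}
\mu_{U_0,h_0}(\sigma)\prod_{s_i<s}(1+a_{s_i})(1+\sigma_{v_{s_i}})\cdot\exp\Big(-\int_0^s(1+a_t)(1+\sigma_{v_t})\,dt\Big).
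\end{equation}
It vanishes unless $\sigma=1$ outside $U_s$. Let $\nu^1$ denote $\nu^a$ for $a\equiv1$. For $u\in U_s$ we have $h_s(u)=h_0(u)+\sum_{x\in U_0\setminus U_s}J_{ux}-\nu^1_s(u)$. Hence, when $\sigma=1$ outside $U_s$,
\begin{equation}\label{eq:energy-left}
H_{U_0,h_0}(\sigma)-\nu^1_s\cdot\sigma=H_{U_s,h_s}(\sigma)+(\text{a function of the history}).
\end{equation}
So, as a function of such $\sigma$, \eqref{eq:joint} is proportional to $\exp(H_{U_s,h_s}(\sigma)-\nu^a_s\cdot\sigma)$. The same calculation applies to the final state. This proves (1).

Sum \eqref{eq:joint} over $\sigma$. By (1), the sum is multiplied by the expression in (2) at an arrival, and between arrivals its logarithmic derivative is minus that expression. This proves (2).

For (3), the ratio of the joint densities under $\Prb_a$ and $\Prb$ is
\[
\exp\Big(I^a+\int\big(\log(1+a_s)-a_s\big)\,dN_s\Big).
\]
Take its expectation under $\Prb$ given the history, and use \eqref{eq:IYS} and the symmetry of $S^a$.
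\end{proof}

The last term of \eqref{eq:likelihood} is unchanged when $a$ is replaced by $-a$. Subtracting the two formulas gives the \emph{reflection identity}
\begin{equation}\label{eq:reflection}
\log Z^a-\log Z^{-a}=2Y^a+\int\Big(\log\frac{1+a_s}{1-a_s}-2a_s\Big)\,dN_s.
\end{equation}
For $a\ge0$, the integrand is at least $\frac23a_s^3$.

\subsection{Martingales of the exploration}
By Lemma~\ref{lem:posterior} and Griffiths' inequalities, the unperturbed history has rate
\[
r_s:=1+\avg{\sigma_{v_s}}_s\in[1,2].
\]
From now on $M(\cdot)$, $(\cdot,\cdot)$ and $\norm{\cdot}_p$ refer to this rate. For a function $F$ of the spins and a bounded predictable $a$, define the bounded predictable processes
\[
\varphi^F_s:=\frac{\Cov_s(F,\sigma_{v_s})}{r_s},\qquad(Da)_s:=a_s-\frac{\Cov_s(\nu^a_s\cdot\sigma,\sigma_{v_s})}{r_s}.
\]
The operator $D$ is linear.

\begin{lemma}\label{lem:mart}
It holds that $\avg{F}_*-\Ex F=M(\varphi^F)$ and $Y^a=M(Da)$.
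\end{lemma}

\begin{proof}
Between arrivals, the field at $v_s$ decreases at unit speed. So $\avg{F}_s$ has derivative $-\Cov_s(F,\sigma_{v_s})=-r_s\varphi^F_s$. An arrival conditions the measure on $\sigma_{v_s}=1$, so $\avg{F}_s$ jumps by
\[
\avg{F\cdot(1+\sigma_{v_s})}_s/r_s-\avg{F}_s=\varphi^F_s.
\]
This proves the first identity.

Next consider $\int_{[0,s)}a_t(dN_t-dt)-\avg{\nu^a_s\cdot\sigma}_s$. It starts at $0$ and ends at $Y^a$. By the same calculation, it jumps by $(Da)_s$ at an arrival. Between arrivals its derivative is, for almost every $s$,
\[
-a_s-a_s\avg{\sigma_{v_s}}_s+\Cov_s(\nu^a_s\cdot\sigma,\sigma_{v_s})=-r_s(Da)_s.\qedhere
\]
\end{proof}

We will measure progress against the size of the cluster. Let $w:=\varphi^F$ for $F=\sum_{u\in U_0}\sigma_u$. Then
\begin{equation}\label{eq:w}
M(w)=\sum_{u\in U_0}(X_u-\Ex X_u),\qquad\norm{w}\le n.
\end{equation}
By Griffiths' inequalities, $w_s\ge\Cov_s(\sigma_{v_s},\sigma_{v_s})/r_s=1-\avg{\sigma_{v_s}}_s$. On the other hand, $\Cov_s(F,\sigma_{v_s})$ equals $\frac12(1-\avg{\sigma_{v_s}}_s^2)$ times the difference between the conditional means of $F$ given $\sigma_{v_s}=1$ and given $\sigma_{v_s}=-1$. Therefore
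\begin{equation}\label{eq:phi-bound}
|\varphi^F|\le\tfrac12\min\{1,w\}\qquad\text{whenever }0\le F\le1.
\end{equation}

\section{Realising martingales by small perturbations}\label{sec:realise}

To use \eqref{eq:duality}, we want a small $A$ for which $Y^A$ is close to a prescribed martingale $M(y)$. By Lemma~\ref{lem:mart}, this means solving $DA=y$ approximately.

\begin{lemma}\label{lem:realise}
Let $y\ge0$ be bounded and predictable, and let $K\ge2$ be an integer. There is a bounded predictable $A\ge0$ such that
\begin{enumerate}
\item $DA\le y$;
\item $\norm{A}_3^3\le32K^2\norm{y}^2$;
\item $(|\varphi^F|,\,y-DA)\le100K\norm{y}^2+n\mathrm{e}^{-K/2}\norm{y}$ for every $F$ with values in $[0,1]$.
\end{enumerate}
\end{lemma}

We obtain $A$ by repeated use of the next lemma, which is the heart of the paper.

\begin{lemma}\label{lem:thin}
Let $z$ be predictable, with $0\le z_s\le1/4$ and $|M_s(z)|\le1/4$ for all $s$ and all histories. There is a predictable $a$ with $0\le a\le2/3$ such that
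\begin{enumerate}
\item[(a)] $Da\le\frac43z$;
\item[(b)] $\norm{Da}^2\le2\norm{z}^2$;
\item[(c)] $(z,Da)\ge\frac14\norm{a}_3^3$;
\item[(d)] $(w,Da)\ge\frac45(w,z)$.
\end{enumerate}
\end{lemma}

Lemma~\ref{lem:thin} is proved in Section~\ref{sec:thin}. We first deduce Lemma~\ref{lem:realise} from it.

\subsection{The iteration}

\begin{proof}[Proof of Lemma~\ref{lem:realise}]
Let $y_0=y$. Given a bounded predictable $y_k\ge0$, we first truncate it. Let $\hat y_k=y_k\ind{y_k\le1/8}$. Let $\zeta_k$ be the first time $s$ with $|M_s(\hat y_k)|\ge1/8$, or $\infty$ if there is none. Put
\[
z_k:=\hat y_k\ind{s\le\zeta_k},\qquad d_k:=y_k-z_k\ge0.
\]
The process $z_k$ is predictable. The jumps of $M_s(z_k)$ are at most $1/8$, so $|M_s(z_k)|\le1/4$ always. Let $a_k$ be given by Lemma~\ref{lem:thin} for $z_k$, and define
\[
y_{k+1}:=z_k-\frac1KDa_k,\qquad A:=\frac1K\sum_{k<K^2}a_k.
\]
By (a) and $K\ge2$ we have $y_{k+1}\ge0$, so the construction can be continued. Telescoping gives
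\begin{equation}\label{eq:residual}
y-DA=y_{K^2}+\sum_{k<K^2}d_k\ge0,
\end{equation}
which proves (1).

The processes $z_k$ and $d_k$ have disjoint supports, so $\norm{y_k}^2=\norm{z_k}^2+\norm{d_k}^2$. By (b) and (c),
\[
\norm{y_{k+1}}^2\le\Big(1+\frac2{K^2}\Big)\norm{y_k}^2-\norm{d_k}^2-\frac1{2K}\norm{a_k}_3^3.
\]
Hence $\norm{y_k}\le\mathrm{e}\norm{y}$ for all $k\le K^2$. Summing over $k$ then yields
\begin{equation}\label{eq:budget}
\sum_{k<K^2}\Big(\norm{d_k}^2+\frac1{2K}\norm{a_k}_3^3\Big)\le(1+2\mathrm{e}^2)\norm{y}^2\le16\norm{y}^2.
\end{equation}
By convexity, $\norm{A}_3^3\le K^{-3}(K^2)^2\sum_k\norm{a_k}_3^3\le32K^2\norm{y}^2$. This proves (2).

For (3), write $\varphi=\varphi^F$. We bound the terms of \eqref{eq:residual} separately. By (d) and $w\ge0$,
\[
(w,y_{k+1})\le\Big(1-\frac4{5K}\Big)(w,z_k)\le\Big(1-\frac4{5K}\Big)(w,y_k).
\]
Together with \eqref{eq:w} and \eqref{eq:phi-bound}, this gives
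\[
(|\varphi|,y_{K^2})\le(w,y_{K^2})\le\mathrm{e}^{-4K/5}\norm{w}\norm{y}\le n\mathrm{e}^{-K/2}\norm{y}.
\]

The process $d_k$ is non-zero only where $y_k>1/8$ or $s>\zeta_k$. Where $y_k>1/8$, we have $|\varphi|\le1/2\le4d_k$. For the times after $\zeta_k$, recall that $\Ex F+M(\varphi)$ takes values in $[0,1]$, so its conditional variance at $\zeta_k$ is at most $1/4$. Also $|M(z_k)|\ge1/8$ on the event $\zeta_k<\infty$. Thus, by \eqref{eq:isometry} and Chebyshev's inequality,
\[
\norm{\varphi\,\ind{s>\zeta_k}}^2\le\tfrac14\Prb[\zeta_k<\infty]\le16\norm{z_k}^2.
\]
It follows that $(|\varphi|,d_k)\le4\norm{d_k}^2+4\norm{z_k}\norm{d_k}\le8\mathrm{e}\norm{y}\norm{d_k}$. By Cauchy--Schwarz and \eqref{eq:budget}, $\sum_k\norm{d_k}\le4K\norm{y}$. Since $32\mathrm{e}<100$, (3) follows.
\end{proof}

\subsection{Thinning and reflection}\label{sec:thin}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
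Let $Z_s:=1-M_s(z)\in[3/4,5/4]$ and $Z:=1-M(z)$. We will choose $a$ so that $Z^{-a}=Z$.

Put $b_s:=z_s/Z_{s-}\in[0,1/3]$. An arrival multiplies $Z_s$ by $1-b_s$, and between arrivals $\log Z_s$ has derivative $b_sr_s$. By \eqref{eq:density}, the law of the history reweighted by $Z$ therefore has rate $(1-b_s)r_s$. In view of Lemma~\ref{lem:posterior}(2), we need
\begin{equation}\label{eq:match}
(1-a_s)\big(1+\avg{\sigma_{v_s}}_{U_s,h_s+\nu^a_s}\big)=(1-b_s)r_s.
\end{equation}
For each history, consider the integral equation
\[
\nu_s(u)=\int_0^sa_t\ind{v_t=u}\,dt,\qquad a_s=1-\frac{(1-b_s)r_s}{1+\avg{\sigma_{v_s}}_{U_s,h_s+\nu_s^+}},
\]
where $\nu^+$ is the coordinatewise positive part. The formula for $a_s$ is bounded, measurable in $s$, and uniformly Lipschitz in $\nu_s$. Picard iteration thus gives a unique solution, and it is predictable. By \eqref{eq:GHS} the denominator lies in $[r_s,2]$, so $0\le b_s\le a_s\le2/3$. Hence $\nu=\nu^a\ge0$, equation \eqref{eq:match} holds, and $Z^{-a}=Z$. Below we write $I,Y,S$ for $I^a,Y^a,S^a$.

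\smallskip
\emph{Proof of (a).} Let $\Delta_s=\avg{\sigma_{v_s}}_{U_s,h_s+\nu_s}-\avg{\sigma_{v_s}}_s$. Then \eqref{eq:match} reads $a_sr_s=b_sr_s+(1-a_s)\Delta_s$. By \eqref{eq:GHS}, $0\le\Delta_s\le\Cov_s(\nu_s\cdot\sigma,\sigma_{v_s})$. Hence $Da\le b\le\frac43z$.

\smallskip
\emph{Proof of (b).} Applying \eqref{eq:isometry} conditionally on $\sigma$ gives $\Ex I^2=\Ex\int a_s^2(1+\sigma_{v_s})\,ds=\norm{a}^2$. By \eqref{eq:IYS} and $\avg{S}_*=0$, we also have $\Ex I^2=\Ex Y^2+\Ex S^2$. Now take expectations in \eqref{eq:likelihood} for $-a$. Using $\Ex Y=0$, the bound $\log(1-x)+x\le-x^2/2$ for $0\le x<1$, and \eqref{eq:subgauss}, we get
\[
\Ex\log Z\le-\tfrac12\norm{a}^2+\tfrac12\Ex S^2=-\tfrac12\Ex Y^2=-\tfrac12\norm{Da}^2.
\]
On the other hand, $\log(1-x)\ge-x-x^2$ for $|x|\le1/4$. So $\Ex\log Z\ge-\Ex M(z)^2=-\norm{z}^2$, and (b) follows.

\smallskip
\emph{Proof of (c).} Both $Z=Z^{-a}$ and $Z^a$ are probability densities, so Jensen's inequality gives $\Ex[Z(\log Z^a-\log Z)]\le0$. By the reflection identity \eqref{eq:reflection} and $Z\ge3/4$,
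\[
0\ge2\Ex[ZY]+\frac23\Ex\Big[Z\int a_s^3\,dN_s\Big]\ge2\Ex[ZY]+\frac12\norm{a}_3^3.
\]
Since $\Ex[ZY]=-\Ex[M(z)M(Da)]=-(z,Da)$, this is (c).

\smallskip
\emph{Proof of (d).} Fix $u\in U_0$. The spin $\sigma_u$ has the same mean under $\Prb$ and $\Prb_{-a}$. Computing both means with Lemma~\ref{lem:posterior}(1) gives
\[
\Ex X_u=\Ex\big[Z\big(X_u+\ind{u\in U_*}\avg{\sigma_u}_{U_*,\nu_T}\big)\big].
\]
For $u\in U_*$, \eqref{eq:GHS} gives $0\le\avg{\sigma_u}_{U_*,\nu_T}\le\avg{\sigma_uS}_*$. For $u\notin U_*$ we have $\avg{\sigma_uS}_*=0$. Since $Z\le5/4$, we obtain
\[
\Ex[M(z)X_u]=\Ex\big[Z\,\ind{u\in U_*}\avg{\sigma_u}_{U_*,\nu_T}\big]\le\tfrac54\Ex[\sigma_uS].
\]
Moreover $\Ex[\sigma_uI]=0$, because $\Ex[I\mid\sigma]=0$. So \eqref{eq:IYS} gives $\Ex[\sigma_uS]=\Ex[\sigma_uY]=\Ex[X_uY]$. Summing over $u$ and using \eqref{eq:w} and Lemma~\ref{lem:mart}, we conclude that $(w,z)\le\frac54(w,Da)$.
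\end{proof}

\section{Variance decay for bounded functions}\label{sec:bounded}

We now pass from one cluster to all of them. The outcome is a weak Poincar\'e inequality in the sense of \cite{RW01}.

\begin{lemma}\label{lem:weak}
There is an absolute constant $c>0$ with the following property. Let $n\ge2$ and $0<\delta\le1/4$. For any zero-field model on at most $n$ vertices, and any $f$ with values in $[0,1]$ and $\Var_\mu(f)\ge\delta$,
\[
\cE(f)\ge c\cdot\max\left\{\frac{\delta^{4/3}}{n^{1/3}\log^2(n/\delta)},\ \frac{\delta^{5/4}}{(n+\Var_\mu H)^{1/4}\log^{3/2}(n/\delta)}\right\}.
\]
\end{lemma}

The second bound already implies Theorem~\ref{thm:warm}.

\begin{proof}[Proof of Theorem~\ref{thm:warm}]
Each $f_t=\PSW^tf$ has values in $[0,1]$. Its variance is at most $1/4$ and is non-increasing in $t$. Suppose that $\Var_\pi(f_t)\in(2^{-i-1},2^{-i}]$, where $i\ge2$ and $2^{-i}>\delta$. By \eqref{eq:one-step}, \eqref{eq:ghost} and Lemma~\ref{lem:weak} with $n+1$ vertices, the next step reduces the variance by
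\[
\Omega\big(2^{-5i/4}\,\cV^{-1/4}\log^{-3/2}(n/\delta)\big).
\]
So the variance leaves this interval within $O((2^i\cV)^{1/4}\log^{3/2}(n/\delta))$ steps. Summing this geometric series over $i$ proves the first claim.

For the second, let $f$ be the indicator of a set $B$ and take $\delta=\epsilon^2/\Gamma$. Then
\[
|\pi_0\PSW^t(B)-\pi(B)|=|\Cov_\pi(\pi_0/\pi,f_t)|\le\sqrt{\Gamma\delta}=\epsilon.\qedhere
\]
\end{proof}

It remains to prove Lemma~\ref{lem:weak}.

\subsection{Exploring all clusters}
Let $\sigma\sim\mu$ and $W_1=W$. In \emph{stage} $j$, take the first vertex $\rho_j$ of $W_j$ as the root, and run the exploration on $W_j$ with the relative spins $\tau^j_u=\sigma_{\rho_j}\sigma_u$. Let $W_{j+1}$ be its final set $U_*$. Stages with $W_j=\varnothing$ are empty. After $n$ stages we have revealed the partition $\cC$. Let $\cF_j$ be generated by the histories of the first $j$ stages.

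We claim that, given $\cF_{j-1}$, the signs of the clusters already found are independent and uniform, and that the spins in $W_j$ are independent of them with law $\mu_{W_j,0}$. Suppose this holds for $j$. Then $\sigma_{\rho_j}$ is a uniform sign independent of $\tau^j$, and stage $j$ is an instance of Section~\ref{sec:explore} driven by $\tau^j$ alone. By Lemma~\ref{lem:posterior}(1), after this stage $\tau^j$ has the symmetric law $\mu_{W_{j+1},0}$ on $W_{j+1}$. The claim follows for $j+1$. In particular, $\Ex[f\mid\cF_n]=\Ex[f\mid\cC]$ for every $f$.

A \emph{family} $A=(A_j)$ consists of a bounded predictable process for each stage, where $A_j$ may also depend on the clusters found before stage $j$. Let $M_j$, $I_j$, $Y_j$ and $S_j$ be the objects of Section~\ref{sec:explore} for stage $j$, and let $D$ act stage by stage. In this section we extend the notation by summing over stages:
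\[
I^A=\sum_jI_j^{A_j},\qquad M(A)=\sum_jM_j(A_j),\qquad(A,A')=\sum_j\Ex\int A_{j,s}A'_{j,s}r_{j,s}\,ds,
\]
and similarly for $\norm{A}_p^p$. Fewer than $n$ bonds are found in total, so the constant family $1$ has $\norm{1}_1=\norm{1}^2\le n$.

\begin{lemma}\label{lem:stages}
For any families $A$ and $A'$,
\[
\Ex[I^A\mid\sigma]=0,\qquad\Ex[I^A\mid\cF_n]=M(DA),\qquad\Ex[I^AI^{A'}]=\Ex[M(A)M(A')]=(A,A').
\]
\end{lemma}

\begin{proof}
The variable $I_j^{A_j}$ has mean zero given $\sigma$ and $\cF_{j-1}$, and $M_j(A_j)$ has mean zero given $\cF_{j-1}$. This gives the first identity, and shows that different stages are orthogonal in both sums. The third identity then follows from \eqref{eq:isometry}.

For the second, $S_j^{A_j}$ is a linear combination of products $\sigma_{\rho_j}\sigma_u$ with $\cF_j$-measurable coefficients, where $u$ lies outside the cluster of $\rho_j$. It therefore has mean zero given $\cF_n$. Now apply \eqref{eq:IYS} and Lemma~\ref{lem:mart}.
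\end{proof}

The next lemma is where the energy enters.

\begin{lemma}\label{lem:L1}
If the families $B\ge0$ and $y$ satisfy $DB\le y$, then $\norm{B}_1\le\norm{y}\sqrt{n+\Var_\mu H}$.
\end{lemma}

\begin{proof}
Let $R:=H(\sigma)+I^1$. By Lemma~\ref{lem:stages}, $\Var R=\Var_\mu H+\norm{1}^2\le n+\Var_\mu H$.

Write $H_j=H_{W_j,0}(\sigma)$. As a function of $\tau^j$, this is the function $H_{U_0,h_0}$ of stage $j$. By \eqref{eq:energy-left} in the final state, $H_j+I_j^1-H_{j+1}$ is $\cF_j$-measurable. Hence $H+\sum_{i<j}I^1_i-H_j$ is $\cF_{j-1}$-measurable for every $j$. In particular, $R$ is $\cF_n$-measurable.

The terms $I_i^1$ with $i>j$ have mean zero given $\cF_j$. So $\Ex[R\mid\cF_j]$ equals $\avg{H_j}_*+Y_j^1$ plus an $\cF_{j-1}$-measurable term. By Lemma~\ref{lem:mart}, $R-\Ex R=M(\kappa)$, where
\[
\kappa_{j,s}=\varphi^{H_j}_s+(D1)_s=1+\frac{\Cov_s(H_j-\nu^1_s\cdot\tau^j,\ \tau^j_{v_s})}{r_{j,s}}.
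\]
By \eqref{eq:energy-left}, the covariance equals $\Cov_s(H_{U_s,h_s},\tau^j_{v_s})$. It is non-negative by Griffiths' inequalities, so $\kappa\ge0$. Using Lemma~\ref{lem:stages} again,
\[
\norm{B}_1=\Ex[I^BI^1]=\Ex[I^BR]=(DB,\kappa)\le(y,\kappa)\le\norm{y}\sqrt{\Var R}.\qedhere
\]
\end{proof}

\subsection{Proof of the weak Poincar\'e inequality}

\begin{proof}[Proof of Lemma~\ref{lem:weak}]
Let $g=\Ex[f\mid\cC]$ and $q=\Var(g)=\Var_\mu(f)-\cE(f)$. If $\cE(f)\ge\delta/2$, the lemma holds. So assume $q\ge\delta/2$. Set
\[
K:=\lceil2\log(8n^2/\delta)\rceil,\qquad\eta:=\frac1{400K}.
\]

Let $F_j(\tau^j):=\Ex[f\mid\cF_{j-1},\tau^j]$. This function has values in $[0,1]$, and it depends on the past only through the clusters already found. We have $\Ex[f\mid\cF_j]=\avg{F_j}_*$. By Lemma~\ref{lem:mart}, the family $\varphi=(\varphi^{F_j})_j$ satisfies $g-\Ex g=M(\varphi)$. In particular, $\norm{\varphi}^2=q$.

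Let $\varphi^+$ and $\varphi^-$ be the positive and negative parts of $\varphi$. In each stage, and for each of the finitely many possible lists of earlier clusters, apply Lemma~\ref{lem:realise} to $\eta\varphi_j^+$ and to $\eta\varphi_j^-$. This gives families $A^+,A^-\ge0$. Put
\[
A:=A^+-A^-,\qquad B:=A^++A^-\ge|A|.
\]

We first show that $I^A$ correlates with $g$. Given $\cF_{j-1}$, each of $\varphi_j^+$ and $\varphi_j^-$ has norm at most $1/2$. Summing Lemma~\ref{lem:realise}(3) over the two signs and the $n$ stages gives
\[
(\varphi,\eta\varphi-DA)\le100K\eta^2q+n^2\mathrm{e}^{-K/2}\eta\le\frac{\eta q}4+\frac{\eta\delta}8\le\frac{\eta q}2.
\]
Hence $\Ex[gI^A]=(\varphi,DA)\ge\eta q/2$ by Lemma~\ref{lem:stages}. Since $\Ex[I^A\mid\sigma]=0$ and $\Ex(I^A)^2=\norm{A}^2\le\norm{B}^2$, inequality \eqref{eq:duality} yields
\begin{equation}\label{eq:lower}
\cE(f)\ge\frac{\eta^2q^2}{4\norm{B}^2}.
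\end{equation}

We now bound $\norm{B}^2$ in two ways. By Lemma~\ref{lem:realise}(2),
\[
\norm{B}_3^3\le4\big(\norm{A^+}_3^3+\norm{A^-}_3^3\big)\le128K^2\eta^2q\le q.
\]
H\"older's inequality gives $\norm{B}^2\le\norm{B}_3^2\norm{1}_1^{1/3}\le q^{2/3}n^{1/3}$. Alternatively, $DB\le\eta|\varphi|$ by Lemma~\ref{lem:realise}(1), so Cauchy--Schwarz and Lemma~\ref{lem:L1} give
\[
\norm{B}^2\le\big(\norm{B}_1\norm{B}_3^3\big)^{1/2}\le\eta^{1/2}q^{3/4}(n+\Var_\mu H)^{1/4}.
\]
Substituting into \eqref{eq:lower},
\[
\cE(f)\ge\max\left\{\frac{\eta^2q^{4/3}}{4n^{1/3}},\ \frac{\eta^{3/2}q^{5/4}}{4(n+\Var_\mu H)^{1/4}}\right\}.
\]
The lemma follows from $q\ge\delta/2$ and $1/\eta=O(\log(n/\delta))$.
\end{proof}

\section{The spectral gap of Swendsen-Wang dynamics}\label{sec:gap}

Lemma~\ref{lem:weak} degrades for functions of small variance, such as indicators of rare events. We remove this loss by revealing bonds until the event is no longer rare. This works because the lemma holds for every zero-field model.

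Take $\delta=1/128$ in Lemma~\ref{lem:weak}, and recall that a function with values in $[0,1]$ has variance at most $1/4$. We obtain a number $\Lambda=O(n^{1/3}\log^2n)$ such that
\begin{equation}\label{eq:weak}
\Var_\mu(f)\le\frac1{128}+\Lambda\,\cE(f)
\end{equation}
for every zero-field model on at most $n$ vertices and every $f$ with values in $[0,1]$.

\begin{lemma}\label{lem:capacity}
For any zero-field model on at most $n$ vertices, and any $f$ with values in $[0,1]$ and $\mu(f>0)\le1/2$,
\[
\mu(f=1)\le\tfrac18\,\mu(f>0)+4(\Lambda+1)\,\cE(f).
\]
\end{lemma}

Theorem~\ref{thm:gap} follows from this by the standard truncation method (see \cite{BCLS95}).

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Consider a zero-field model on at most $n$ vertices. Let $F\ge0$ satisfy $\mu(F>0)\le1/2$. For $i\in\mathbb{Z}$, put
\[
f_i:=\min\{2^{-i}(F-2^i)^+,1\},\qquad p_i:=\mu(F>2^i),\qquad\Sigma:=\sum_{i\in\mathbb{Z}}4^ip_i<\infty.
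\]
Since $\sum_i2^i|f_i(\sigma)-f_i(\sigma')|=|F(\sigma)-F(\sigma')|$, we have $\sum_i4^i\cE(f_i)\le\cE(F)$. Lemma~\ref{lem:capacity} gives $p_{i+1}\le p_i/8+4(\Lambda+1)\cE(f_i)$. Multiplying by $4^i$ and summing,
\[
\Sigma/4\le\Sigma/8+4(\Lambda+1)\cE(F).
\]
Therefore $\Ex F^2\le4\Sigma\le128(\Lambda+1)\cE(F)$.

Now let $f$ be any real function, and let $x$ be a median of $f$. Apply the above to $(f-x)^+$ and $(f-x)^-$, whose Dirichlet forms sum to at most $\cE(f)$. This gives
\begin{equation}\label{eq:poincare}
\Var_\mu(f)\le\Ex(f-x)^2\le128(\Lambda+1)\,\cE(f).
\end{equation}
The theorem follows from \eqref{eq:ghost} and from \eqref{eq:poincare} with $n+1$ in place of $n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:capacity}]
Cut the intervals of Section~\ref{sec:ghost} into finitely many pieces of length at most $1/3$. Reveal, one piece at a time, whether it carries a bond. Let $\mathcal{G}_k$ be the information after $k$ steps.

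Consider a piece of length $\ell$ of the pair $\{u,v\}$. If it is empty, the conditional weight of $\sigma$ is multiplied by $\exp(-\ell(1+\sigma_u\sigma_v))$. If it carries a bond, the weight is multiplied by a constant times $\ind{\sigma_u=\sigma_v}$. Hence, given $\mathcal{G}_k$, the pair $(\sigma,\cC)$ is distributed as in another zero-field model on at most $n$ vertices. That model is obtained by contracting the pairs known to be open, and its couplings are the total unrevealed lengths.

The martingale $g_k=\Ex[f\mid\mathcal{G}_k]$ starts at $g_0\le1/2$ and ends at $g=\Ex[f\mid\cC]$. It at most doubles in one step. Indeed, an empty piece multiplies each conditional probability by at most $\exp(2/3)<2$. A bond conditions on $\sigma_u=\sigma_v$, which has conditional probability at least $1/2$ by Griffiths' inequalities.

Let $\zeta$ be the first $k\ge0$ with $g_k\ge1/4$, or $\infty$ if there is none. Then $g_\zeta\le1/2$ when $\zeta<\infty$. By optional stopping, $\Prb[\zeta<\infty]\le4\Ex f\le4\mu(f>0)$. If $f(\sigma)=1$, then either $\zeta<\infty$ and $f-g_\zeta\ge1/2$, or $\zeta=\infty$ and $f-g\ge1/2$. Therefore
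\[
\mu(f=1)\le4\,\Ex\big[\Var(f\mid\mathcal{G}_\zeta)\,\ind{\zeta<\infty}\big]+4\,\cE(f).
\]
Applying \eqref{eq:weak} to the model at step $\zeta$ gives
\[
\Var(f\mid\mathcal{G}_\zeta)\le\tfrac1{128}+\Lambda\,\Ex[(f-g)^2\mid\mathcal{G}_\zeta].
\]
Hence $\mu(f=1)\le\frac{16}{128}\mu(f>0)+4(\Lambda+1)\cE(f)$.
\end{proof}

\begin{remark}
In the proof of Lemma~\ref{lem:L1} we saw that $H+I^1$ is $\cF_n$-measurable. Hence $\cE(H)\le\Ex(I^1)^2\le n$, which is a version of the Li--Sokal bound \cite{LS89}. By \eqref{eq:poincare}, every ferromagnetic Ising model with consistent fields has specific heat $O(n^{1/3}\log^2n)$. So $\cV^{1/4}=\widetilde O(n^{1/3})$ always holds. This relates our two exponents: $1/3$ is the fixed point of $x\mapsto(1+x)/4$.
\end{remark}

\appendix

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:most}]
Let $\pi_\alpha\propto\wt^\alpha$, and let $\mathsf{S}(\alpha)\in[0,n\log2]$ be its Shannon entropy. Differentiation gives
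\[
\mathsf{S}'(\alpha)=-\alpha\Var_{\pi_\alpha}(\log\wt)=-\frac1\alpha\Var_{\pi_\alpha}\big(\log(\wt^\alpha)\big).
\]
Hence $\int_0^\infty\Var_{\pi_\alpha}(\log(\wt^\alpha))\,d\alpha/\alpha\le n\log2$. Let $\mathcal{B}$ be the set of $\alpha$ at which this variance exceeds $Ln$. By Markov's inequality, $\int_{\mathcal{B}}d\alpha/\alpha\le1/L$. Outside $\mathcal{B}$ we have $\cV\le2Ln$, and Theorem~\ref{thm:warm} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:glauber}]
Glauber dynamics picks a uniformly random edge $e$ and resamples its state given the states $\omega_{-e}$ of the other edges. Its Dirichlet form is $\frac1m\sum_e\Ex\Var(g\mid\omega_{-e})$.

Let $(\sigma,\omega)$ have the joint law of Section~\ref{sec:SW}. The chains $\sigma\to\omega\to\sigma'$ and $\omega\to\sigma\to\omega'$ have the same non-zero eigenvalues. Hence, for any function $g$ of $\omega$,
\[
\Gap(\PSW)\Var(g)\le\Ex\Var(g\mid\sigma)\le\sum_{e\in E}\Ex\Var(g\mid\sigma,\omega_{-e})\le\sum_{e\in E}\Ex\Var(g\mid\omega_{-e}).
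\]
The second step is the Efron--Stein inequality, which applies because the edges are independent given $\sigma$. So the spectral gap of Glauber dynamics is at least $\Gap(\PSW)/m$, and Theorem~\ref{thm:gap} finishes the proof.
\end{proof}

\end{document}
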